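\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hyp}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Hyperbolic cone-manifold structures and simple closed curves:\\ an answer to Bowditch's question}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A discrete and faithful representation of a closed surface group into $PSL_2\R$ takes every essential simple closed curve to a hyperbolic isometry. Bowditch asked whether the converse holds. We prove that it does, in every genus and every Euler class. Goldman's ergodicity conjecture follows in genus at least three. It also follows that almost every representation of non-zero Euler class is the holonomy of a hyperbolic cone-manifold structure with any prescribed cone angles that are multiples of $2\pi$ and compatible with the Euler class.

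The proof starts from a cone-manifold structure provided by a theorem of Lin, and moves one cone point of angle $4\pi$ while keeping the holonomy fixed. We show that this produces arbitrarily short loops. We then show, using Dehn twists, that short loops at a common point have holonomies in a cyclic group. These two facts are incompatible.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A curve that ought to be there}

Let $S$ be a closed orientable surface of genus $g\ge 2$, and let $\rho:\pi_1(S)\To PSL_2\R$ be a representation. Its Euler class $\E(\rho)$, regarded as an integer, satisfies $|\E(\rho)|\le 2g-2$. By a theorem of Goldman, equality holds exactly when $\rho$ is \emph{Fuchsian}, meaning discrete and faithful. Any other representation can be the holonomy of a hyperbolic structure only if cone points are allowed.

Mathews \cite{Mathews} proved that almost every $\rho$ with $|\E(\rho)|=2g-3$ is the holonomy of a cone-manifold structure, provided that it takes some non-separating simple closed curve to an elliptic. He left open whether such a curve exists, and asked what happens in the other Euler classes.

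A curve of this kind is missing elsewhere too. Bowditch \cite[Question C]{Bowditch} asked in 1998 whether every non-Fuchsian representation takes some simple closed curve to a non-hyperbolic element. March\'e and Wolff \cite{MW16} showed that a positive answer would settle Goldman's conjecture \cite{Goldman06} on the ergodicity of the mapping class group action.

Here we answer Bowditch's question. The argument runs in the opposite direction to that of \cite{Mathews}: cone-manifold structures are used to find the curve.

\subsection{Results and discussion}

Simple closed curves are always assumed essential. Call $\rho$ \emph{totally hyperbolic} if it takes every simple closed curve to a hyperbolic element.

\begin{thm}\label{main}
Let $S$ be a closed orientable surface of genus $g\ge2$. A representation $\rho:\pi_1(S)\To PSL_2\R$ is totally hyperbolic if and only if it is Fuchsian.
\end{thm}

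March\'e and Wolff \cite{MW16,MW19} settled genus $2$. In higher genus, Lin \cite{Lin} recently settled Euler class zero, and Wan \cite{Wan} proved that the totally hyperbolic representations have measure zero when $0<|\E|\le g-1$. When the image is a closed surface group the theorem is Gabai's simple loop theorem \cite{Gabai}; other discrete representations are studied in \cite{Discrete,Wan}. Theorem \ref{main} has no restriction on the Euler class and no exceptional null set. The corresponding statement for punctured surfaces is false \cite{Yang}.

In the following corollaries the character variety carries its symplectic measure.

\begin{cor}\label{ergodic}
If $|e|<2g-2$ and $(g,e)\ne(2,0)$, the mapping class group acts ergodically on the non-elementary characters of Euler class $e$.
\end{cor}

The excluded case is not ergodic \cite{MW16}. In genus at least $3$, the range $|e|\le g-1$ is due to Lin and Wan \cite{Lin,Wan}.

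\begin{cor}\label{angles}
Let $0<|e|<2g-2$, and let $m_1,\dots,m_j$ be positive integers with sum $2g-2-|e|$. Almost every representation of Euler class $e$ is the holonomy of a hyperbolic cone-manifold structure with cone angles $2\pi(1+m_1),\dots,2\pi(1+m_j)$.
\end{cor}

Without control of the angles this is proved in \cite{Lin}. For $|e|=2g-3$, Deroin and Tholozan \cite{DT} prove it for every representation.

Our starting point is Lin's theorem that a totally hyperbolic representation is the holonomy of a cone-manifold structure. If there are cone points, we gather all but one simple one at a point $o$, and move the remaining one, $p$. When $p$ is locally as far from $o$ as possible, two shortest paths from $p$ to $o$ make an angle greater than $\pi$ on both sides. Moving $p$ between them shortens both. Since the total angle is $4\pi$, they eventually meet at an angle of exactly $\pi$, and as $p$ moves on it leaves behind a new geodesic loop at $o$. This cannot go on for ever unless the loops become arbitrarily short. A separate argument shows that they cannot.

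The surgery which moves cone points goes back to Tan \cite{Tan}; see also \cite{CDF14}. Calsamiglia, Deroin and Francaviglia \cite{CDF23} use it to degenerate translation surfaces with fixed periods. The observation that the motion cannot degenerate in finite time, when no simple closed curve is elliptic, appears in \cite{Lin}.

The proof does not say which kind of non-hyperbolic element occurs.

\begin{qn}
Does every representation with dense image take some simple closed curve to an elliptic?
\end{qn}

\subsection{Structure of this paper}

Section \ref{sec:background} states the theorems we quote and describes how to move, merge and split cone points. Section \ref{sec:deduction} reduces all the results above to two propositions. The first, which produces short loops, is proved in section \ref{sec:necks}. The second, which constrains their holonomy, is proved in section \ref{sec:short}.

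\section{Background}\label{sec:background}

\subsection{Cone-manifold structures and holonomy}

A \emph{structure} is a hyperbolic cone-manifold structure on $S$ whose cone angles are of the form $2\pi(1+m)$, where the integer $m\ge1$ is the \emph{order} of the cone point. We orient $S$ so that the developing map preserves orientation. The area is less than $4\pi g$. The universal cover is CAT($-1$), so each homotopy class of paths contains a unique geodesic.

A \emph{loop} is always a homotopically non-trivial based loop. A shortest loop at a point is either simple or a simple loop reached along a tail, so it is freely homotopic to a simple closed curve. As in \cite{Mathews}, capital letters denote loops and lower case letters their holonomies.

\begin{thm}[Lin {\cite[Theorem 1.1]{Lin}}]\label{lin}
Every totally hyperbolic representation is the holonomy of a structure.
\end{thm}

\begin{thm}[Goldman \cite{Goldman03}; see {\cite[\S2]{MW16}}]\label{torus}
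If $\rho$ is totally hyperbolic and $A,B$ are simple loops crossing once, then $\Tr[a,b]\notin[-2,18]$.
\end{thm}

We use two further classical results. A hyperbolic surface with geodesic boundary has a pants decomposition whose lengths are bounded in terms of its topology and its boundary lengths (Bers; see \cite[Chapter 5]{Buser}). The group of units of an integral domain which is finitely generated over $\Z$ is finitely generated (Roquette; see \cite[Chapter 2, \S7]{Lang}).

\emph{Except in section \ref{sec:corollaries}, $\rho$ is from now on totally hyperbolic, and all structures have holonomy $\rho$.}

\subsection{Moving cone points}

Mark a finite set of points which includes the cone points. A \emph{segment} is a geodesic between marked points with no marked point in its interior. It develops to a geodesic segment in $\hyp^2$.

Let $q$ be a cone point of order $m$. Let $d$ be its distance from the other marked points, and $\sigma$ the length of a shortest loop at $q$. The open ball about $q$ of radius $\min(d,\sigma/2)$ is an $(m+1)$-fold cover of a disc in $\hyp^2$, branched over its centre $z$. We may replace it by the cover of the same disc branched over another point. This does not change the holonomy. Repeating the operation, we \emph{move} $q$ so that $z$ follows a given path.

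During a move, the length of the geodesic in each homotopy class of paths between marked points varies continuously. A segment remains a segment under small moves, and its length is the distance between its developed endpoints. Under a long move it persists until it \emph{breaks} into a concatenation of two or more segments.

\begin{lem}\label{move}
As functions of the distance travelled by $z$, the quantity $d$ is $1$-Lipschitz, and $\log\sigma$ is $1$-Lipschitz while $\sigma<2d$. Hence a move along a path of finite length can be continued as long as $d$ stays away from $0$.
\end{lem}

\begin{proof}
A shortest path to another marked point is a segment with one fixed end, which gives the first claim. When $\sigma<2d$, a shortest loop is a segment, and its holonomy is hyperbolic. Its length $L$ satisfies $\sinh(L/2)=\sinh(\ell/2)\cosh u$, where $\ell$ is the translation length and $u$ is the distance from $z$ to the axis. So $|\nabla L|\le2\tanh(L/2)\le L$. Thus $\min(d,\sigma/2)$ stays away from $0$ if $d$ does.
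\end{proof}

In particular, moving $q$ along a shortest segment to another marked point decreases $d$ at unit rate.

\subsection{Merging and splitting}

\begin{lem}\label{merge}
If there is a marked point other than $q$, then $q$ can be merged with one or more of the other marked points. The merged point has a loop of length at most $\max(\sigma,2d)+2d$.
\end{lem}

\begin{proof}
While $\sigma<2d$, move $q$ along a shortest segment to another marked point. By lemma \ref{move} we reach $\sigma\ge 2d>0$. This segment is now one of $m+1$ radii of length $d$ with the same developed image. Their far ends are distinct, since otherwise two of them would form a simple loop whose holonomy fixes a point. Slit along these radii and reglue cyclically. The far ends become one marked point, and $q$ falls into $m+1$ regular points, which we unmark. A shortest loop at $q$, extended at each end along a slit, gives the required loop.
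\end{proof}

A \emph{configuration} is a structure with exactly two marked points: a cone point $p$ of angle $4\pi$, and a point $o$, which may be regular. Only $p$ will move. We use the following notation.
\begin{itemize}
\item The \emph{height} $h$ is the distance from $o$, and $H=h(p)$.
\item $N_r=\{h<r\}$.
\item $s$ and $\sigma$ are the lengths of shortest loops at $o$ and at $p$ respectively.
\end{itemize}
A move along which $H\ge r$ does not change $N_r$. In particular it does not affect loops at $o$ of length less than $2r$.

\begin{lem}\label{split}
Suppose some structure has a single cone point $q$, and a shortest loop at $q$ has length $L$. Then there is a configuration with $s\le L<2H$.
\end{lem}

\begin{proof}
The ends of a shortest loop $C$ divide the angle at $q$ into two sectors. One of them exceeds $2\pi$. Otherwise both equal $2\pi$, and then $c$ and $c^{-1}$ take the developed image of $q$ to the same point, which is impossible as $c$ is hyperbolic.

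Inside that sector choose two directions at angle $2\pi$, neither tangent to a shortest loop. The rays in these directions are unique shortest paths from $q$ up to some length $L'>L/2$, so they are disjoint from each other and from $C$. Slit along both and reglue crosswise. The far ends become a point $p$ of angle $4\pi$. The point $q$ splits into a regular point and a point $o$ at which $C$ is based. The old distance from $q$ descends to a $1$-Lipschitz function vanishing at $o$, so $H\ge L'$.
\end{proof}

\section{Bowditch's question}\label{sec:deduction}

\subsection{Two propositions which cannot both apply}

\begin{prop}\label{shrink}
Let $0<\mu\le\infty$, and let $X_0$ be a configuration with $s<\min(\mu,2H)$. Then $s$ can be made arbitrarily small by moves from $X_0$ along which $s<3\mu$.
\end{prop}

\begin{prop}\label{cyclic}
There is $\mu>0$ such that, in any configuration, the holonomies of any two loops at $o$ of length less than $3\mu$ generate a cyclic group.
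\end{prop}

\begin{proof}[Proof of theorem \ref{main}, assuming propositions \ref{shrink} and \ref{cyclic}]
A Fuchsian representation is totally hyperbolic. Suppose $\rho$ is totally hyperbolic and not Fuchsian. The structure given by theorem \ref{lin} then has cone points. Merge them into one, and apply lemma \ref{split} to obtain a configuration with $s<2H$.

By proposition \ref{shrink} with $\mu=\infty$, there are configurations with $s$ arbitrarily small. In such a configuration, move $p$ towards $o$ until $H\le s$. Then $\sigma\le3s$, so merging $p$ with $o$ gives a single cone point with a loop of length at most $5s$. Splitting again, we obtain a configuration $X_0$ with $s<\min(\mu,2H)$, where $\mu$ is now the constant of proposition \ref{cyclic}.

Consider moves from $X_0$ along which $s<3\mu$. A shortest loop at $o$ at one moment still has length less than $3\mu$ at nearby moments. By proposition \ref{cyclic}, the holonomies of all the shortest loops which ever occur therefore have the same axis and commensurable translation lengths.

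Conjugate so that this axis is the imaginary axis. The entries of lifts to $SL_2\R$ of generators of $\rho(\pi_1(S))$ generate a finitely generated domain, and the eigenvalues of the diagonal elements are units in it. So the translation lengths along the axis generate a finitely generated subgroup of $\R$. The commensurable lengths above thus lie in a cyclic subgroup, and $s$ is bounded below. This contradicts proposition \ref{shrink}.
\end{proof}

\subsection{Ergodicity and prescribed cone angles}\label{sec:corollaries}

\begin{proof}[Proof of corollary \ref{ergodic}]
By \cite[Theorem 1.6]{MW16}, for these $(g,e)$ the action is ergodic on the non-elementary characters of Euler class $e$ which take some simple closed curve to a non-hyperbolic element. By theorem \ref{main} this is all of them.
\end{proof}

\begin{proof}[Proof of corollary \ref{angles}]
Structures with these cone angles exist \cite{Troyanov}. Their holonomies have Euler class $\pm e$ \cite[Proposition 2.1]{Mathews}, and reflection exchanges the signs.

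The set of such holonomies is open. Indeed, take a geodesic triangulation whose vertices include the cone points, and perturb the holonomy and the developed vertices equivariantly. The triangles stay non-degenerate. The angle at each vertex varies continuously and is a multiple of $2\pi$, so it is constant. A non-empty invariant open set has full measure by corollary \ref{ergodic}.
\end{proof}

\section{How to wring a surface's neck}\label{sec:necks}

We prove proposition \ref{shrink}. Let $\X$ be the set of configurations reachable from $X_0$ by moves along which $s<3\mu$. Suppose, for a contradiction, that $s\ge\epsilon>0$ on $\X$. Note that $\epsilon<\mu$.

\subsection{Keeping our distance}

\begin{lem}\label{apart}
For every $K>0$ there is $\eta\in(0,\epsilon)$ such that the following hold in every member of $\X$ with $s<\mu$ and $H\le K$.
\begin{enumerate}
\item $\sigma>\eta$.
\item Distinct segments from $p$ to $o$ of length at most $H+\eta$ develop to segments making an angle at least $\eta$.
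\end{enumerate}
\end{lem}

A geodesic from $p$ to $o$ which is not a segment has length at least $H+\min(\sigma,s)$. So, by the first part, segments from $p$ to $o$ \emph{cannot break while their length is at most $H+\eta$}.

\begin{proof}
Put $\eta_1=e^{-K-1}\epsilon/4$. We first show that $\sigma\ge\eta_1$ under the weaker assumptions $s<2\mu$ and $H\le K+1$. If not, move $p$ along a shortest segment until $H\le\epsilon/4$. By lemma \ref{move}, $\sigma<\epsilon/4$ throughout, and there is always a loop at $o$ of length $2H+\sigma$. While $H\ge\mu$ the value of $s$ is unchanged, and afterwards $s\le 2H+\sigma<3\mu$. So we stay in $\X$ and finish with $s<\epsilon$, a contradiction.

Now choose $\eta\le 1$ with $\eta(2+\sinh(K+1))<\eta_1$. This gives the first part. If two segments violate the second, their far ends develop to points less than $\eta_1-\eta$ apart. Move $p$ along the first segment until its length is at most $\epsilon/4$. Both segments keep length less than $H+\eta_1$, so neither breaks as long as $s<2\mu$.

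This inequality persists. Until $H$ first reaches $\mu/2$ the value of $s$ is unchanged, and after that the two segments form a loop of length less than $\mu+2\eta_1<2\mu$. At the end they form a loop of length less than $\epsilon/2+\eta_1<\epsilon$, a contradiction.
\end{proof}

\subsection{Necks and forks}

A \emph{neck} is a point $x$ with $0<h(x)<H$ from which two shortest paths to $o$ leave in opposite directions. These paths form a simple segment from $o$ to itself. Segments coming from different necks are disjoint away from $o$ and are not homotopic, so there are at most $6g-3$ necks.

For $r\le H$, the image of $\pi_1(N_r)$ in $\pi_1(S)$ is generated by loops of length less than $2r$. If such a geodesic loop is not a product of shorter loops, its midpoint is a neck. This is Gromov's short basis argument, and it has two consequences:
\begin{itemize}
\item if $s<2H$, there is a neck of height $s/2$;
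\item if all necks lie in $N_r$, every loop in $N_H$ is homotopic into $N_r$.
\end{itemize}

A \emph{fork} is a pair of shortest paths from $p$ to $o$, its \emph{prongs}, which make an angle greater than $\pi$ on both sides. The prongs form a loop at $o$ of length $2H$. They develop to segments from a point $z$ making an angle $2\psi<\pi$. If $2w$ is the distance between the developed far ends, then
\begin{equation}\label{width}
\sinh w=\sinh H\,\sin\psi .
\end{equation}
We call $\psi$ the \emph{half-angle} and $w$ the \emph{half-width}.

\subsection{Sliding downhill}

Take a forked member of $\X$ with $s<\mu$, and choose a fork of least half-angle. By lemma \ref{apart}, $w>0$. To \emph{slide} is to move $z$ along the perpendicular bisector of the developed far ends, towards their midpoint and possibly through it.

Parametrise the directions at $p$ by $\R/4\pi\Z$, so that the direction of motion corresponds to $0$ and $2\pi$, and the prongs to $\psi$ and $2\pi-\psi$. During the slide $w$ is constant, $\psi$ increases, and \eqref{width} holds. At the midpoint $\psi=\pi/2$ and $H=w$. We stop if another path becomes as short as the prongs, and call this a \emph{tie}.

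\begin{lem}\label{slide}
Consider a slide during which $H\le K$, and take $\eta$ from lemma \ref{apart}.
\begin{enumerate}
\item If the slide passes the midpoint, it creates a neck of height $w$.
\item Throughout the slide $s<\mu$.
\item There is no tie immediately after the start. If a tie occurs when $2\psi<\pi+\eta$, there is at that moment a fork of half-angle at most $\psi-\eta/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Just after the midpoint the prongs make an angle $2\pi-2\psi$ slightly less than $\pi$. So the loop they form is homotopic to a segment of length $2w$. From the midpoint onwards $N_w$ does not change, and the two open halves of this segment are shortest paths in it. This proves the first part.

The value of $s$ is unchanged until $H$ falls below $\mu/2$. From then on, the class formed by the prongs has length less than $\mu$. This proves the second part.

If a segment develops at angle $\phi$ to the direction of motion, its length changes at rate $-\cos\phi$. So a third segment can catch up with the prongs only if $\phi\le\psi$, and then $\phi\le\psi-\eta$ by lemma \ref{apart}. Its direction at $p$ is within $\phi$ of $0$ or of $2\pi$. Accordingly it makes an angle between $2\pi-2\psi+\eta$ and $2\pi$ with the second or the first prong. This is the required fork. At the start such a fork is excluded by the minimality of $\psi$, so every other shortest segment falls behind.
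\end{proof}

\begin{lem}\label{descend}
Suppose a member of $\X$ with $s<\mu$ has a fork of half-width $w$, and let $w<R\le H$. Then $H$ can be decreased to $R$ through forked members of $\X$ with $s<\mu$.
\end{lem}

\begin{proof}
Slide, and at each tie start again with a fork of least half-angle. By \eqref{width} and lemma \ref{slide}, each tie decreases $\sinh w$ by at least $(1-\cos(\eta/2))\sinh R$. So there are finitely many ties. The half-width stays below $R$, so we reach height $R$ before any midpoint.
\end{proof}

\subsection{One neck too many}

Applied to $X_0$ with $R<\epsilon/2$, the next lemma gives a loop at $o$ of length $2R<\epsilon$. This contradiction will prove proposition \ref{shrink}.

\begin{lem}\label{key}
Let $X\in\X$ satisfy $s<\min(\mu,2H)$, and let $0<R<H$. Let $\Y$ be the set of configurations reachable from $X$ by moves along which $H\ge R$ and $s<\mu$. Then some member of $\Y$ is forked and has $H=R$.
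\end{lem}

\begin{proof}
All members of $\Y$ have the same $N_R$. We use downward induction on the number of necks in $N_R$, which is at most $6g-3$. So we may assume the lemma for every member of $\Y$ and every radius $R'<H$ such that there is a neck with height in $[R,R')$.

\medskip\noindent\emph{Step 1: some member of $\Y$ is forked.}
If some member has a neck of height at least $R$, this follows from the induction hypothesis. Assume there is none. Then $N_R$ contains a neck of height $s/2$, so every move with $H\ge R$ stays in $\Y$.

We claim that $H$ is bounded on $\Y$. Choose $R_0<R$, larger than the height of every neck, such that $\overline{N}_{R_0}$ is a subsurface. If $H$ is very large, the bound on area gives a point with height between $R+1$ and $H-1$ at which there is a very short loop. We obtain a very short simple closed curve which is disjoint from $\overline{N}_{R_0}$ and homotopic into it. It is therefore homotopic to one of finitely many boundary curves. These have fixed hyperbolic holonomy, so they have no very short representatives. This proves the claim.

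Let $H^*>R$ be the supremum of $H$, and choose $X_n\in\Y$ with $H\to H^*$. Normalise the developing maps so that $p$ develops to a fixed point $z$. By lemma \ref{apart} there is $t>0$ such that, for large $n$, we can move $p$ within $\Y$ to any point $z'$ within $t$ of $z$, and no segment which is shortest at one such point breaks at another. Hence
\[
H(z')=\min_i \operatorname{dist}(z',y_{n,i}),
\]
where the $y_{n,i}$ are at most $2\pi/\eta$ points of $\hyp^2$. Pass to a subsequence so that they converge to points $y_i$.

The function $\min_i\operatorname{dist}(\cdot,y_i)$ has a local maximum at $z$. The directions from $z$ to the nearest $y_i$ lie in no closed half-plane, since otherwise moving directly away from that half-plane would increase all the least distances. So the maximum is strict. For large $n$, therefore, $H$ has a local maximum near $z$. There, for the same reason, the developed directions of the shortest segments lie in no closed half-plane. But points of $\R/4\pi\Z$ at pairwise distance at most $\pi$ lie in an arc of length $\pi$. So two of these segments form a fork.

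\medskip\noindent\emph{Step 2: sliding through.}
Let $r$ be the infimum of the half-widths of forks in $\Y$. If $r<R$ we are done by lemma \ref{descend}. Suppose $r\ge R$; we derive a contradiction.

Take $\eta$ from lemma \ref{apart} with $K=r+1$. Choose $R'=r+\delta$, with $0<\delta<\min(1,\eta/8)$ so small that
\[
\sinh R'\,\cos(\eta/4)<\sinh r,
\]
and so small that a slide with $w\ge r$ and $H\le R'$ has length less than $\eta/8$. By \eqref{width}, every fork in $\Y$ with $H\le R'$ has half-angle greater than $\pi/2-\eta/4$, and
\begin{equation}\label{flat}
|\psi-\pi/2|<\eta/4
\end{equation}
holds while we slide it with $H\le R'$. Such a slide stays in $\Y$, since $H\ge w\ge R$. By lemma \ref{slide}, a tie would give a fork of half-angle less than $\pi/2-\eta/4$. So there are no ties, and we can slide through the midpoint until $H$ is slightly greater than $R'$. This creates a neck with height in $[R,R')$.

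By the definition of $r$ and lemma \ref{descend}, some member of $\Y$ is forked with $H\le R'$. Slide it through. By the induction hypothesis we can then reach a forked member of $\Y$ with $H=R'$, without changing $N_{R'}$. Slide this through, apply the induction hypothesis again, and continue indefinitely.

\medskip\noindent\emph{Step 3: counting.}
Consider the segments from $o$ to itself of length less than $2R'$. They are determined by $N_{R'}$. When $H=R'$, marked points of the universal cover are at least $\min(\eta,R)$ apart, and the cone angles are fixed. So a ball of radius $2R'$ contains a bounded number of marked points, and the number of these segments is bounded. We obtain a contradiction by showing that each slide which starts at $H=R'$ increases this number.

The slide creates one such segment, in the class formed by the prongs. This class was not a segment before the midpoint, because the prongs then formed a geodesic through $p$.

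Suppose that one of the old segments breaks during the slide. It breaks at $p$ into two segments $\tau,\tau'$ to $o$, making an angle $\pi$. Each has length less than $H+2\delta$, and one, say $\tau$, has length less than $R'$. By the choice of $\delta$, both keep length at most $H+\eta$ during the whole slide, forwards and backwards, and so remain segments.

At the two moments when $H=R'$, the length of $\tau$ is at least $R'$. So this length has a critical point between them, where $\tau$ develops perpendicular to the direction of motion. By \eqref{flat} and lemma \ref{apart}, $\tau$ is one of the prongs. At the moment of breaking $\tau'$ is opposite to $\tau$, so for the same reason it is the other prong. The broken segment thus lies in the class formed by the prongs, which was not a segment at the start. So no old segment breaks, and the number increases.
\end{proof}

\section{Short loops stick together}\label{sec:short}

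We prove proposition \ref{cyclic}. If it fails, there is a sequence of configurations, each with two loops at $o$ whose lengths tend to $0$ and whose holonomies do not generate a cyclic group. We suppress the index, pass to subsequences freely, and conjugate so that $o$ always develops to the same point.

Hyperbolic isometries which move this point by distances tending to $0$ must tend to the identity, since a non-trivial rotation is not a limit of hyperbolics. We lift such elements to $SL_2\R$ near the identity.

\subsection{Twisting in small steps}

Consider a four-holed sphere in $S$, with embedded interior and essential boundary curves. Take standard generators with $AA'BB'=1$, and put $C=BB'$. Choose lifts to $SL_2\R$ with $aa'bb'=1$, and for $t\in\R$ define
\[
f_1(t)=\Tr(a\,c^tbc^{-t}),\qquad f_2(t)=\Tr(a'\,c^tbc^{-t}).
\]
The curves $AB$ and $A'B$ are simple. For integers $t$, the values above are the traces of their images under powers of the Dehn twist about $C$.

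\begin{lem}\label{twist}
Suppose that, along the sequence, $a,a'\to1$ while $\Tr b$ and $\Tr b'$ are bounded. Then eventually neither $f_1$ nor $f_2$ has a real zero.
\end{lem}

\begin{proof}
We treat $f_1$; the argument for $f_2$ is the same. Diagonalise $c$, with eigenvalues $e^{\pm\ell/2}$, where $\ell\to0$. Write the diagonal entries of $a$ as $\alpha\pm x$ and those of $b$ as $\beta\pm y$. The traces of $a$ and $ca$ tend to $2$, so $\alpha\to1$ and $x\ell\to0$. The traces of $b$ and $c^{-1}b$ are bounded, so $\beta$ and $y\ell$ are bounded. We have
\[
f_1(t)=Q+Pe^{t\ell}+P'e^{-t\ell},\qquad Q=2(\alpha\beta+xy),\quad P=a_{21}b_{12},\quad P'=a_{12}b_{21}.
\]
Since $PP'=(\alpha^2-x^2-1)(\beta^2-y^2-1)$,
\[
Q^2-4PP'=4\left(\alpha^2+\beta^2-1+2\alpha\beta xy+(\alpha^2-1)y^2+(\beta^2-1)x^2\right).
\]
Thus $\ell^2Q\to0$ and $\ell^2(Q^2-4PP')\to0$. If $f_1(t_0)=0$, then
\[
f_1(t_0+u)=-Q(\cosh u\ell-1)\pm\sqrt{Q^2-4PP'}\,\sinh u\ell ,
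\]
which tends to $0$ uniformly for $|u|\le1$. Taking $t_0+u$ to be an integer gives an elliptic simple closed curve, a contradiction.
\end{proof}

\subsection{Cutting out the short loops}

We use a standard consequence of the cut locus. If every point of a compact surface is within $R$ of a basepoint, then its fundamental group is generated by simple loops of length at most $3R$, disjoint except at the basepoint.

Moving $p$ towards $o$, without touching the two given loops, we may assume $H\to0$. As $r$ increases, the image of $\pi_1(N_r)$ in $\pi_1(S)$ runs through fundamental groups of nested subsurfaces, so it grows a bounded number of times. Hence we can choose radii $r'\to0$ and a fixed $r>0$ such that:
\begin{itemize}
\item $\overline N_{r'}$ is a subsurface containing $p$ and the two loops in its interior;
\item $\pi_1(N_r)$ and $\pi_1(\overline N_{r'})$ have the same image.
\end{itemize}
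Let $\Sigma$ be the union of $\overline N_{r'}$ with those complementary components which are discs. Its boundary consists of circular arcs centred at $o$ or $p$, of total length $O(r')$. There are no cone points outside $\Sigma$.

The surface $\Sigma$ is planar. Otherwise two of its short generators would cross once, and their commutator would have trace tending to $2$, contrary to theorem \ref{torus}. Joining $o$ to the boundary by shortest paths gives standard generators $C_1,\dots,C_m$, oriented as $\partial\Sigma$, with
\[
C_1\cdots C_m=1,\qquad c_i\to1 .
\]
The holonomy of $\Sigma$ is not cyclic, so $m\ge3$. No complementary component is an annulus. For an annulus joining $C_i$ to $C_j$ would give a punctured torus whose commutator has trace $\Tr(c_ic_j)\to2$.

Let $U_i$ be the component of $N_r\setminus\Sigma$ adjacent to $C_i$. By the choice of $r$, it meets no other boundary curve of $\Sigma$, and every loop in it is homotopic to a power of $C_i$. So it is not a whole complementary component, and it contains a point of height $r/2$. There are two cases: some $U_i$ has area bounded below, or all their areas tend to $0$.

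\subsection{First case: a thick side}

Suppose $U_i$ has area at least $\kappa>0$. Write $C=C_i$, and move the basepoint onto this boundary curve along a short path.

\begin{lem}
There is a simple loop $B$ of bounded length, outside the interior of $\Sigma$, such that $b$ fixes neither fixed point of $c$.
\end{lem}

\begin{proof}
Fix $R>2r$ with $8\pi g/R<\kappa/2$. By the coarea formula there is $R'\in[R/2,R]$ such that $\overline N_{R'}$ is a subsurface with boundary of length less than $\kappa/2$. Let $U\supset U_i$ be the component of $\overline N_{R'}\setminus\operatorname{int}\Sigma$ containing $C$. Every point of $U$ is joined to $\partial\Sigma$ within $U$ by a path of length at most $R$.

If $U$ met another boundary curve of $\Sigma$, it would contain a simple arc of length at most $2R$ from $C$ to such a curve. Closing this arc through $\Sigma$ gives a simple loop of bounded length crossing $C$ once. Its commutator with $C$ has holonomy tending to $1$, contrary to theorem \ref{torus}. So $U$ meets only $C$, and $\pi_1(U)$ is generated by simple loops of bounded length, disjoint except at the basepoint.

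Their holonomies have no common fixed point at infinity. If they had, we could put it at $\infty$ in the upper half-plane and pull back $dx/y$ to $U$. This form has norm $1$ and its derivative is the area form. Stokes' theorem would then bound the area of $U$ by the length of $\partial U$, which is less than $\kappa$.

If no generator moves both fixed points of $c$, there are generators $B_1,B_2$ such that $b_1$ moves only one of them and $b_2$ only the other. Every product $b_1^{\pm1}b_2^{\pm1}$ moves both, and one of the loops $B_1^{\pm1}B_2^{\pm1}$ is homotopic to a simple loop.
\end{proof}

After inverting $B$ if necessary, $B$ and $C$ span a pair of pants with $BB'=C$. Choose a pair of pants in $\Sigma$ with $AA'C=1$ and $a,a'\to1$. We have a four-holed sphere as in lemma \ref{twist}, with $b$ bounded, whose holonomy group has no fixed point at infinity.

Suppose first that neither $a$ nor $b$ commutes with $c$. Then $P$ and $P'$ are not both zero, for otherwise $a,b,c$ would be simultaneously triangular. The off-diagonal entries of $a'=a^{-1}c^{-1}$ have signs opposite to those of $a$. So, as $t$ tends to one end of $\R$, the functions $f_1$ and $f_2$ tend to opposite infinities. But $f_1(0)$ and $f_2(0)$ both differ from $\Tr b$ by amounts tending to $0$, and $|\Tr b|>2$, so they have the same sign. Hence $f_1$ or $f_2$ has a zero, contrary to lemma \ref{twist}.

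We know that $b$ does not commute with $c$. It remains to treat the case where $a$, and hence $a'$, does. Put $D=A'B$. Its holonomy $d$ is bounded, is hyperbolic, and fixes neither fixed point of $c$. Twisting $j=1$ or $2$ times about $D$ gives new standard generators
\[
A,\qquad D^jA'D^{-j},\qquad D^jBD^{-j},\qquad B',
\]
which satisfy the same hypotheses. The holonomies of the first two have different axes. The holonomies of the last two cannot commute for both values of $j$: otherwise $d$ would preserve the axis of $b$, and $a'$ would commute with $b$. So for one value of $j$ we are in the situation of the previous paragraph. The first case is therefore impossible.

\subsection{Second case: thin sides}

Suppose the area of every $U_i$ tends to $0$. At a point of height $r/2$ in $U_i$ there is then a very short simple geodesic loop, necessarily parallel to $C_i$. It develops to a simple geodesic loop in the annulus $\hyp^2/\langle c_i\rangle$. Cut along these loops, discard the side containing $\Sigma$, and glue in the corresponding ends of the annuli. The result is a complete hyperbolic surface without cone points.

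Consequently, on each component $V$ of the complement of $\Sigma$, the representation $\rho$ is the holonomy of a hyperbolic structure with geodesic boundary, oriented like $S$. If $C_i$ bounds $V$, then $V$ lies to the right of the axis of $c_i$.

Let $I(c_i)$ be the open arc at infinity to the right of this axis. It is the set of points which $c_i$ moves anticlockwise. The direction in which a point is moved is unambiguous here, since all the elements concerned are close to $1$.

\begin{lem}\label{axis}
Eventually the $c_i$ all have the same axis.
\end{lem}

\begin{proof}
If not, some fixed point $\xi$ of $c_m$ is not fixed by all the $c_i$. Since their product is $1$, some $c_i$ moves $\xi$ anticlockwise, so $\xi\in I(c_i)$. The curve $C_iC_m$ is simple, so $\gamma=c_ic_m$ is hyperbolic. We claim that either $c_m$ and $\gamma$ both have a fixed point in $I(c_i)$, or $c_i$ and $\gamma$ both have a fixed point in $I(c_m)$.

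Suppose $\gamma$ has no fixed point in $I(c_i)$. It moves $\xi$ anticlockwise, hence all of $I(c_i)$. So $c_m=c_i^{-1}\gamma$ moves neither endpoint of $I(c_i)$ clockwise. It fixes at most one of them, so the other lies in $I(c_m)$. Likewise $\gamma$ fixes at most one endpoint, so it has a fixed point $\zeta$ outside $\overline{I(c_i)}$. Then $c_m\zeta=c_i^{-1}\zeta$ is anticlockwise from $\zeta$, so $\zeta\in I(c_m)$. This proves the claim.

We thus have a pair of pants in $\Sigma$ with $AA'C=1$, where $C$ is a boundary curve of $\Sigma$, and where $a$ and $a'$ tend to $1$ and each have a fixed point in $I(c)$. By Bers' theorem there is a pair of pants on the other side of $C$, with $BB'=C$ and bounded traces. It is a hyperbolic pair of pants, so the fixed points of $b$ and $b'$ lie in $I(c)$, and $\Tr b$ and $\Tr b'$ have opposite signs.

The group $\{c^t\}$ is transitive on $I(c)$. For some $t$, then, $a'$ and $c^tbc^{-t}$ share a fixed point, and $f_2(t)$ has the sign of $\Tr b$. The relation $aa'bb'=1$ also gives $f_2(t)=\Tr(a\,c^tb'c^{-t})$. For some other $t$ these two factors share a fixed point, and $f_2(t)$ has the sign of $\Tr b'$. So $f_2$ has a zero, contrary to lemma \ref{twist}.
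\end{proof}

Let $T\cong\R$ be the group of translations along the common axis.

\begin{lem}\label{rational}
If $c_i$ and $c_j$ translate in the same direction, their translation lengths are commensurable.
\end{lem}

\begin{proof}
Otherwise they generate a dense subgroup of $T$. We find a continuous function on $T$ which has a zero, and whose values on this subgroup are traces of simple closed curves. One of these curves is then elliptic, a contradiction.

Suppose $C_i$ and $C_j$ bound the same component $V$. Let $B$ be a simple closed curve crossing each of them once and otherwise lying in $\Sigma\cup V$. Twisting about $C_i$ and $C_j$ gives simple closed curves with traces $\Tr(\tau b)$, for $\tau\in\langle c_i,c_j\rangle$. The oriented axis and its image under $b$ are two boundary geodesics of the universal cover of $V$, so each lies to the right of the other. When $T$ is diagonal, this means that the diagonal entries of $b$ have opposite signs. So $\Tr(\tau b)$ vanishes for some $\tau\in T$.

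Suppose instead that they bound different components. Choose a pair of pants beyond each, with further boundary curves $B_1$ and $B_2$. Orient these as boundary curves of the planar surface formed by $\Sigma$ and the two pants, so that $B_1B_2$ is simple. Twisting gives simple closed curves with traces $\Tr(b_1\tau b_2\tau^{-1})$, for $\tau\in\langle c_i,c_j\rangle$. Lift $b_1$ and $b_2$ with positive trace.

The axes of $b_1$ and $b_2$ lie on the same side of the axis of $T$, and each has that axis on its left. For some $\tau\in T$, the elements $b_1$ and $\tau b_2\tau^{-1}$ share a fixed point, and the trace is positive. For large $\tau$, their axes are at a large distance $\lambda$, each to the left of the other. The trace is then
\[
2\cosh(\ell_1/2)\cosh(\ell_2/2)-2\sinh(\ell_1/2)\sinh(\ell_2/2)\cosh\lambda<0,
\]
where $\ell_1,\ell_2$ are the translation lengths. So again there is a zero.
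\end{proof}

Since $c_1\cdots c_m=1$, the total translation lengths in the two directions are equal. By lemma \ref{rational} all the lengths are therefore commensurable, and the holonomy of $\Sigma$ is cyclic. This contradicts the choice of the sequence. Proposition \ref{cyclic} is proved, and with it theorem \ref{main}.

\end{document}
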